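# A 3D Mesh Generation Algorithm with Explicit Dihedral Angle Bounds

Claude

*Autonomous unpublished manuscript*

## Abstract

I construct size-optimal tetrahedral meshes that conform exactly to an arbitrary piecewise linear complex (PLC) and whose dihedral angles lie between $\pi/8-\varepsilon$ and $7\pi/8+\varepsilon$, for any $\varepsilon>0$. The only exceptions occur inside an input dihedral angle $\phi<\pi/8-\varepsilon$. There the lower bound is $\phi$, which is the best possible. In particular, every polyhedron with no dihedral angle below $22^\circ$ has a size-optimal mesh with all dihedral angles in $[22^\circ,158^\circ]$.

The algorithm builds an additively weighted Voronoi diagram, triangulates its walls by 2D Delaunay refinement, and joins each triangle to the two sites beside it. A wall has the same apparent geometry from both sites, so planar angle bounds become dihedral angle bounds. The configurations responsible for slivers are removed by giving each vertex of the diagram a small cell of its own. The elements are elongated, and the bounds on their aspect ratio and number involve constants that I do not make explicit.

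## 1 Introduction

The usefulness of a finite element mesh depends on its angles and on its size. Large angles spoil the interpolation of gradients, and small angles can spoil the conditioning of the stiffness matrix. For tetrahedra, the angles of most concern are the dihedral angles [24].

In 2D, Delaunay refinement controls angles and size together. Chew [8] obtained uniform meshes with no angle below $\pi/6$. Sastry [21] showed that any bound below $\pi/6$ is compatible with size optimality, except across small input angles, and proposed an extension to 3D as future work.

In 3D, Delaunay refinement controls the ratio of circumradius to shortest edge. This does not exclude a *sliver*, a tetrahedron whose vertices are well spaced but nearly lie on a circle. Its dihedral angles can be arbitrarily close to $0$ and $\pi$. The known remedies either conform to the input with a minuscule or unspecified angle bound, or give a substantial bound while only approximating the boundary. I know of no earlier result that gives a substantial bound for general polyhedra, even with no limit on the number of elements.

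My approach reduces the problem to 2D. A *spire* is a tetrahedron with a small triangular base and a distant apex. Three of its dihedral angles are the angles of the base as seen from the apex. The other three are good unless the base is seen nearly edge-on. I divide the domain into star-shaped cells whose walls are never seen edge-on, mesh the walls, and fill each cell with spires.

The result is Theorem 5.12. The mesh has dihedral angles in $[\pi/8-\varepsilon,\,7\pi/8+\varepsilon]$, except that a sharper input dihedral angle $\phi$ lowers the bound beside it to exactly $\phi$. The input may have internal boundaries and arbitrarily small angles of every kind. The number of elements is within a constant factor of that of any mesh with bounded aspect ratio.

The theorem does not make the elements round. Spires have small face angles, and their aspect ratio is bounded only by a large constant. The face angles are at most $7\pi/8+\varepsilon$, however, so the meshes satisfy Křížek's maximum angle condition [11]. The linear interpolation error estimate therefore holds with an absolute constant.

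## 2 Related Work

### 2.1 Delaunay Refinement and Slivers

Chew's algorithm [8] splits the input segments in advance, so that inserted circumcenters stay inside the domain. Ruppert [20] introduced graded Delaunay refinement and proved it size optimal. Sastry [21] made the advance splitting follow a slowly varying size function. I use the strategy of Chew and Sastry on each wall.

In 3D, Shewchuk [23] obtained a radius-edge ratio of 2 for inputs without acute angles. Sastry [22] reached any ratio above $2/\sqrt3$ away from small input angles. Neither bound excludes slivers. Chew [9] and Li and Teng [14] avoid slivers by perturbing the inserted points. Cheng et al. [5] and Cheng and Dey [4] remove them with weights. The proven angle bounds are positive but extremely small. Quiriny et al. [19] give a recent account of the problem.

### 2.2 Octrees and Lattices

Mitchell and Vavasis [17] mesh any polyhedron with an aspect ratio within a constant factor of the best possible. Their mesh is also size optimal among meshes of bounded aspect ratio. They give no useful numerical angle bound.

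Numerical bounds have come from lattices. Labelle [12] meshes point sets with dihedral angles in $[30^\circ,135^\circ]$, but the guarantee does not extend to a domain boundary. Isosurface stuffing [13] achieves $[10.7^\circ,164.8^\circ]$, and Liang and Zhang [15] obtain a lower bound of about $12^\circ$. Lattice cleaving [3] handles several materials with weaker bounds. These three methods approximate the boundary and do not reproduce arbitrary edges and corners.

Bern et al. [2] classify simplices by their bad angles. They also show that, under a lower bound on dihedral angles, the mesh size cannot be bounded by the number of input vertices alone.

### 2.3 Small Input Angles

Protecting input features with balls, in order of dimension, is a standard technique [6, 18]. My placement of sites follows it. The $60^\circ$ separation in Lemma 5.2 is the geometric fact behind the Besicovitch covering theorem. At sharp corners of a wall, I use Ruppert's concentric splitting [20] and a variant of an estimate of Miller, Pav, and Walkington [16], which also appears in [21].

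## 3 Background

### 3.1 Piecewise Linear Complexes

The domain $\Omega\subset\mathbb R^3$ is compact and is the closure of its interior. A *PLC* is a partition of $\Omega$ into finitely many *features*. Each feature is a connected polyhedral set, open in its affine hull, whose closure is a union of features. Features of dimension 0, 1, 2, and 3 are vertices, segments, facets, and chambers.

The facets at a segment span half-planes that divide space into sectors. A *wedge* is such a sector that belongs to $\Omega$ near the segment. The angles of the wedges are the input dihedral angles.

A *mesh* is a face-to-face tetrahedralization of $\Omega$ in which every feature is a union of relatively open simplices. Every PLC has a mesh. Simplices are closed unless stated otherwise. The *carrier* of a point is the smallest simplex containing it.

### 3.2 Regular Meshes and Size Optimality

The aspect ratio of a tetrahedron is its diameter divided by its inradius. A mesh is *$A$-regular* if all aspect ratios are at most $A$ and tetrahedra sharing a vertex have diameters within a factor $A$. When vertex links are connected, the first condition implies the second with a larger $A$.

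The algorithm starts from any $A$-regular mesh $T_0$, however large $A$ may be. It returns a mesh with at most $C(A,\varepsilon)|T_0|$ elements. This is the sense in which it is *size optimal*, since $T_0$ may be the smallest $A$-regular mesh, or the mesh of [17].

For a simplex $\sigma$ of $T_0$, let $h_\sigma$ be the largest diameter of a tetrahedron containing $\sigma$. Let $h$ be the piecewise linear function equal to $h_v$ at each vertex $v$. On a tetrahedron $\tau$ we have $\operatorname{diam}\tau\le h\le A\operatorname{diam}\tau$, and $|\nabla h|$ is bounded in terms of $A$.

### 3.3 Additively Weighted Voronoi Diagrams

A *site* is a point $p\in\Omega$ with a weight $w_p$. Put
$$f_p(x)=|x-p|-w_p,\qquad u_p(x)=\nabla f_p(x)=\frac{x-p}{|x-p|}.$$
Let $F(x)$ be the minimum of $f_p(x)$ over the sites that share a tetrahedron of $T_0$ with $x$. Those attaining the minimum are *active* at $x$. This is a local version of the additively weighted Voronoi diagram [1].

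The *cell* of $p$ is the set where $p$ is active. The *wall* $W_{pq}$ is the set where both $p$ and $q$ are active. A *junction* is a point with four active sites.

With $d_p=|x-p|$, the cosine rule gives
$$|u_p-u_q|^2=\frac{|p-q|^2-(d_p-d_q)^2}{d_pd_q}.\tag{1}$$
On $W_{pq}$, the angle $\theta$ between $u_p$ and $u_q$ is the *contact angle*. The wall lies on the hyperboloid sheet or plane $f_p=f_q$. Its unit normal $n$ is parallel to $u_p-u_q$, so
$$|u_p\cdot n|=|u_q\cdot n|=\sin(\theta/2).\tag{2}$$

### 3.4 The Visual Metric

Let $\delta>0$ be small. The *visual length* of a vector $v$ tangent to $W_{pq}$ at $x$ is
$$\|v\|=\frac{|v-(v\cdot u_p)u_p|}{\delta\,h(x)}.$$
Tangency means that $v\cdot u_p=v\cdot u_q$. Hence **both sites define the same metric on the wall**. This is the reflection property of the hyperboloid. For the same reason, the metrics of adjacent walls agree along their common curves.

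Each wall has a planar *chart*, which sends $x$ to the stereographic projection of $u_p(x)$ from the pole $(p-q)/|p-q|$. We will always have $|p-q|>|w_p-w_q|$, so $u_p\ne u_q$ on the sheet by (1). Along a ray from $p$, the function $f_p-f_q$ is nondecreasing and has positive derivative at any zero. The chart is therefore injective.

The differential of $u_p$ is a multiple of the projection along $u_p$, so the chart is conformal for the visual metric. In the chart, that metric has the form $|dz|/s(z)$ for a positive function $s$.

## 4 The Spire Algorithm

The algorithm has four steps:

1. Cover $\Omega$ by balls, none of which reaches much beyond the center of another. Their centers are the sites.
2. Add a site at each junction.
3. Triangulate the walls in the visual metric.
4. Join each triangle to its two sites.

### 4.1 Placing the Sites

Fix $0<\eta\le1/200$. Set
$$\lambda_0=\frac1{3A^2},\qquad\lambda_k=\frac{\eta\lambda_{k-1}}{3A^2},\qquad r_\sigma=\lambda_{\dim\sigma}\,h_\sigma .$$
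Process the simplices of $T_0$ by increasing dimension. A point $x\in\sigma$ is *eligible* if $f_p(x)\ge-\eta r_\sigma$ for every site $p$ on the relative boundary of $\sigma$. Choose a maximal set of eligible points with mutual distances at least $r_\sigma$. Make them sites of weight $(1+\eta)r_\sigma$. In particular, every vertex of $T_0$ is a site.

When all sites are placed, multiply each weight by a factor in $[1,1+\mu]$, chosen by Lemma 5.3 to keep the diagram away from degeneracy. I call these sites *old*, and I write $F_0$ for their function $F$.

### 4.2 Replacing the Junctions

Make every junction $y$ of the old diagram a *new* site, with weight chosen so that
$$f_y(x)=|x-y|+F_0(y)-\rho\,h(y).$$
Here $\rho>0$ is small. This step is performed only once.

### 4.3 Triangulating the Walls

The *seams* consist of the wall points that have at least three active sites or lie on a facet. The *nodes* are the junctions, the points of facets with three active sites, and the points where a wall meets a segment. The nodes cut the seams into arcs and closed curves. The seams cut each wall into *panels*.

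**Splitting the seams.** Split each arc so that its first and last pieces have visual length $3/2$. Give the other pieces a common length as close to 1 as possible. Split each closed curve into equal pieces of length as close to 1 as possible. All walls along a seam use the same split. In the chart of each wall, replace the pieces by their chords.

**Cutting off sharp corners.** Suppose a panel has a corner $a_0$ of visual angle $\phi<2\arcsin(1/3)\approx38.9^\circ$. Let $a_1,a_2,\dots$ and $b_1,b_2,\dots$ be the split points along its two sides. Put $t_k=k+\frac12$, and let $m\geq 2$ be the least index with $2t_m\sin(\phi/2)\ge1$. Create the triangles
$$a_0a_1b_1,\qquad a_kb_kb_{k+1},\qquad a_kb_{k+1}a_{k+1}\qquad(1\le k<m),$$
and remove them from the panel.

**Refining.** What remains of a panel is a planar polygonal region $P$, possibly with holes, slits, and isolated vertices. Form its constrained Delaunay triangulation [7]. A circumcenter is *hidden* if the segment to it from the interior of its triangle meets an edge of $P$. While some triangle has a circumcenter $z$ that is not hidden and a circumradius greater than $s(z)$, insert $z$ and retriangulate.

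### 4.4 Forming the Tetrahedra

Map the vertices from each chart back to its wall. For every triangle $abd$ of $W_{pq}$, output the straight tetrahedra $pabd$ and $qabd$.

### 4.5 Choice of Parameters

The parameters are chosen in the order $\eta,\mu,\rho,\delta$. First, $\eta$ is small in terms of $\varepsilon$. Then $\mu$ comes from Lemma 5.1, and $\rho$ from Lemmas 5.5 and 5.8 and inequality (4). Finally, $\delta$ is small in terms of all of these. Each parameter depends only on $A$ and $\varepsilon$.

## 5 An Analysis of the Algorithm

I first bound the contact angles, then the corner angles of the panels, then the angles of the triangles, and finally the angles of the tetrahedra.

The letters $c$ and $C$ denote positive constants that may change from line to line. They depend only on $A$ and $\eta$ and, from Section 5.3 on, also on $\rho$. The same holds for constants in $O(\cdot)$. I write $X\asymp Y$ for $cY\le X\le CY$. A term $o(1)$ tends to zero with $\delta$, uniformly over all PLCs and all $A$-regular meshes $T_0$.

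### 5.1 The Old Sites

**Lemma 5.1.** *If $\mu$ is small enough, the following hold for every permitted choice of weights.*

*(a) For each point $x$ of a simplex $\sigma$, some site $p\in\sigma$ has $f_p(x)<0$.*

*(b) A site $p$ in a tetrahedron $\tau$ is at distance at least $2w_p$ from each face of $\tau$ that does not contain $p$.*

*(c) If $p\ne q$ are sites in $\tau$ and $w_p\ge w_q$, then $|p-q|\ge w_p-2\eta w_q$.*

*(d) Each tetrahedron $\tau$ contains at most $C$ sites, and their weights are $\asymp\operatorname{diam}\tau$.*

*Proof.* Consider the weights before they are perturbed. An eligible point of $\sigma$ is within $r_\sigma$ of a site chosen for $\sigma$. An ineligible point has $f_p<-\eta r_\sigma$ for a boundary site. Thus $\min_{p\in\sigma}f_p\le-\eta r_\sigma$ on $\sigma$, which gives (a).

Let $k=\dim\sigma\ge1$, and apply this bound to a $(k-1)$-face $\sigma'$ of $\sigma$. Each $f_p$ is 1-Lipschitz. So an eligible point of $\sigma$ has distance at least $\eta(r_{\sigma'}-r_\sigma)\ge\eta\lambda_{k-1}h_\sigma/2$ from $\sigma'$. Its barycentric coordinates in $\sigma$ are therefore at least $\eta\lambda_{k-1}/2$.

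A face of $\tau\supseteq\sigma$ that misses this point omits a vertex of $\sigma$. Every altitude of $\tau$ is at least $2h_\sigma/A^2$. So the distance to that face is at least $\eta\lambda_{k-1}h_\sigma/A^2=3r_\sigma$. For $k=0$, the altitude itself exceeds $3r_\sigma$. This proves (b) with room to spare.

For (c), there are three cases. If $p$ and $q$ have the same carrier $\sigma$, then $|p-q|\ge r_\sigma\ge w_p-\eta w_q$. If one carrier is a proper face of the other, it is the carrier of $p$, and the eligibility of $q$ gives the same inequality. Otherwise (b) applies.

Part (d) follows by packing. The weights in a tetrahedron are comparable, so all four statements survive the perturbation when $\mu$ is small. ∎

By (a) and (b), **every site active at $x$ lies in the carrier of $x$**. Hence, on each tetrahedron, $F_0$ is the minimum over the sites in that tetrahedron, and it is 1-Lipschitz there.

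For two sites in one tetrahedron and any point $x$, the inequality $|p-q|\le d_p+d_q$ and part (c) give
$$2\min(d_p,d_q)\ge(1-2\eta)\min(w_p,w_q)-|f_p(x)-f_q(x)|.\tag{3}$$
So wherever $f_p$ and $f_q$ nearly agree, both sites are at distance at least $ch$, and both functions have second derivatives $O(1/h)$.

**Lemma 5.2.** *If two old sites $p,q$ are active at $x$, then $|u_p-u_q|\ge1-2\eta$.*

*Proof.* Assume that $D=w_p-w_q\ge0$. We have $d_p-d_q=D$. Since $F_0<0$, we also have $d_p\le w_p$ and $d_q\le w_q$. Lemma 5.1(c) gives
$$|p-q|-D\ge(1-2\eta)w_q,\qquad|p-q|+D\ge(1-2\eta)w_p .$$
Substitute these into (1). ∎

The next lemma makes the later estimates uniform. Scale a tetrahedron $\tau$ to diameter 1, and let $I$ be a set of four or five old sites in $\tau$. Call $I$ *$\kappa$-degenerate* if there is a point $x\in\tau$ at which $|f_p-f_q|\le\kappa$ for all $p,q\in I$ and one of the following holds:

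- $|I|=5$;
- $|I|=4$, and $x$ is within $\kappa$ of $\partial\tau$;
- $|I|=4$, and the tetrahedron with vertices $u_p(x)$, $p\in I$, has volume at most $\kappa$.

**Lemma 5.3.** *For some $\kappa=\kappa(A,\eta)>0$, the weights can be chosen so that no set is $\kappa$-degenerate.*

*Proof.* Choose the factors independently and uniformly from $[1,1+\mu]$. For $I=\{p_0,\dots,p_k\}$, define
$$G(x)=\big(|x-p_i|-|x-p_0|\big)_{i=1}^k .$$
This map is smooth away from the sites. Suppose that $I$ is $0$-degenerate, and consider the vector $(w_{p_i}-w_{p_0})_{i=1}^k$. If $k=4$, it lies in the image of $G$. If $k=3$, it lies in $G(\partial\tau)$ or is a critical value of $G$. These sets have measure zero by Sard's theorem, so $0$-degeneracy has probability zero.

The data consisting of $\tau$, the positions of the sites in $I$, and their unperturbed weights range, up to translation, over a compact set on which Lemma 5.1(c) holds. For small $\kappa$, (3) shows that $\kappa$-degeneracy is a closed condition on the data and the factors. Its probability is therefore upper semicontinuous in the data. It decreases pointwise to zero as $\kappa\to0$, and by Dini's argument it does so uniformly.

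Each site lies in at most $C$ tetrahedra. So each of these events shares random factors with at most $N=N(A,\eta)$ others. Choose $\kappa$ so that each event has probability at most $1/(4N)$. By the Lovász local lemma [10], with positive probability none occurs. ∎

Consequently, each old junction $y$ is the center of a ball of radius $ch(y)$ that lies in the interior of a tetrahedron and in which only the four sites of $y$ can be active. By (3) and the inverse function theorem, we may take this ball to contain no old site and no other junction. Shrinking $c$ makes these balls disjoint.

### 5.2 The New Sites

At an old junction, the four vectors $u_p$ may be nearly cocircular. This is the analogue of a sliver, and it gives some panels very sharp corners. The new sites remove such corners. The next lemma bounds what this costs in contact angle, and it is the origin of the constant $\pi/8$.

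**Lemma 5.4.** *Let $u_1,\dots,u_4$ be unit vectors with mutual distances at least $1-2\eta$. For every unit vector $e$,*
$$\min_i u_i\cdot e\le\sqrt{\tfrac12+2\eta}<\tfrac34 .$$

*Proof.* For $i\ne j$ we have $u_i\cdot u_j\le\frac12+2\eta$. Among any four vectors in a plane, two have a nonnegative inner product. Apply this to the projections onto $e^\perp$. It gives a pair with $u_i\cdot u_j\ge(u_i\cdot e)(u_j\cdot e)$. The two factors cannot both exceed $\sqrt{1/2+2\eta}$. ∎

**Lemma 5.5.** *For small $\rho$, the following hold after Step 2.*

*(a) The cell of a new site $y$ lies in the ball $B(y,5\rho h(y))$. Outside this ball, $f_y-F_0\ge\rho h(y)/5$ throughout the tetrahedron containing $y$. Only $y$ is active in the open ball $B(y,\rho h(y)/2)$.*

*(b) Every contact angle is at least $\arccos\sqrt{1/2+2\eta}-O(\rho)$.*

*(c) At most four sites are active at any point. If there are four, they are a new site $y$ and three old sites. The gradients $u_1,u_2,u_3$ of the old sites form a triangle with angles in $[29^\circ,122^\circ]$, and $u_y$ is within $O(\rho)$ of a unit normal of this triangle. The four gradients span a tetrahedron of volume at least $c$.*

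*Proof.* Write $h=h(y)$ and $x=y+te$ with $|e|=1$. For the four old sites active at $y$,
$$f_i(x)=F_0(y)+t\,u_i(y)\cdot e+O(t^2/h).$$

(a) Lemma 5.4 gives $f_y-F_0\ge t/4-\rho h-O(t^2/h)$. At $t=5\rho h$, this is at least $\rho h/5$. Since $F_0$ is 1-Lipschitz, $f_y-F_0$ is nondecreasing in $t$ and is at most $2t-\rho h$. This proves (a). In particular, the new cells are disjoint.

(b) Lemma 5.2 handles two old sites. Suppose that $y$ and the old site $j$ are active at $x$. Then $u_y(x)=e$, and the expansion gives
$$u_j(y)\cdot e\le\min_iu_i(y)\cdot e+O(\rho).$$
Also $u_j(x)=u_j(y)+O(\rho)$. Now apply Lemma 5.4.

(c) Four old sites could be active only at an old junction, and only the new site is active there. So consider a point $x$ at which $y$ and three old sites are active. The triangle $u_1u_2u_3$ has sides at least $1-2\eta$ and circumradius at most 1. Its angles are therefore at least $29^\circ$, and hence at most $122^\circ$.

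Each difference $f_i-f_j$ vanishes at both $x$ and $y$. Thus $(u_i-u_j)\cdot u_y=O(\rho)$ at $x$, and $u_y$ is within $O(\rho)$ of a unit normal. The triangle has circumradius at least $(1-2\eta)/\sqrt3$, so its plane is within $0.83$ of the origin. Hence $u_y$ is at least $0.17-O(\rho)$ from that plane. ∎

Choose $\eta$ and $\rho$ so that every contact angle satisfies
$$\theta\ge\max\{44^\circ,\ \pi/4-\varepsilon\}.\tag{4}$$
New cells lie in the interiors of tetrahedra of $T_0$. It therefore remains true that every site active at $x$ lies in the carrier of $x$.

**Lemma 5.6.** *The cell of $p$ is the union of the segments $[p,x]$, where $x$ lies on a wall of $p$. On $[p,x)$, only $p$ is active. The set $(p,x]$ lies in the same feature as $x$.*

*Proof.* Let $p$ be active at $x\ne p$, and let $x'\in[p,x)$. For any other site $q$ in a tetrahedron containing $x$,
$$f_q(x')\ge f_q(x)-|x-x'|\ge f_p(x)-|x-x'|=f_p(x').$$
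Equality throughout would make $q$ active at $x$ with $u_q=u_p$, contrary to (4). So only $p$ is active at $x'$.

The site $p$ is active near $p$, by Lemmas 5.1(c) and 5.5(a). A ray from $p$ into a tetrahedron leaves it through a face that misses $p$, and $p$ is not active there. At the last point of the ray where $p$ is active, a second site is active too.

Finally, $p$ lies in the carrier of $x$. So $(p,x]$ lies in the relative interior of that carrier, which is contained in one feature. ∎

### 5.3 The Panels

**Lemma 5.7.** *Fix $L$, and let $x$ be a wall point. Take the neighborhood of $x$ of radius $L\delta h(x)$, measured inside $\Omega$, and magnify it by $1/(\delta h(x))$. The walls and features in it are $o(1)$-close, in $C^1$, to a part of one of these configurations:*

1. *a planar wall, possibly met orthogonally by a facet, or by a segment together with its facets;*
2. *three half-planar walls along a line, possibly with a facet orthogonal to the line;*
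3. *six planar walls at a junction, away from all facets and segments.*

*Proof.* It suffices to show that any sequence of inputs and points with $\delta\to0$ has a subsequence with such a limit. Consider the boundedly many sites in tetrahedra that meet the neighborhood. Pass to a subsequence along which, for each of them, $(f_p-F)/h$ either tends to zero on the neighborhood or stays above a positive constant. Call the sites of the first kind *relevant*. Only they can be active, and there are at least two of them.

Relevant sites are at distance at least $ch$ from $x$, by (3) and Lemma 5.5(a). Subtract $F(x)$ from their functions and magnify. Along a further subsequence, each converges in $C^1$ to an affine function or tends to $+\infty$.

The limiting gradients of the relevant sites are affinely independent, for the following reasons.

- Four old sites cannot be relevant. Otherwise Lemma 5.3 and the inverse function theorem would give an old junction $y$ within $o(h)$ of $x$. Then $f_y$ would be below their functions by nearly $\rho h$.
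- At most one new site is relevant, by Lemma 5.5(a).
- The estimates in Lemmas 5.2 and 5.5(b,c) change by $o(1)$ when equalities among the $f_p$ are relaxed by $o(h)$. So the limiting gradients are distinct. Two or three distinct unit vectors are always affinely independent, and four are independent by Lemma 5.5(c).

By Lemmas 5.1(b) and 5.5(a), every relevant site lies in every simplex of $T_0$ that meets the neighborhood. The limiting gradients are therefore parallel to each such simplex. So the neighborhood contains no vertex of $T_0$. There are only two relevant sites if it meets a segment, and at most three if it meets a facet. In both cases, the limiting walls are orthogonal to that feature.

All intersections in the limit are thus transversal, and the implicit function theorem gives the convergence. ∎

This justifies the description of seams and panels in Section 4.3. No configuration contains two nodes or a closed seam. So the visual lengths of the seam arcs and closed curves tend to infinity, and their ordinary pieces have length $1+o(1)$.

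The charts are also uniformly controlled. On a wall, $|x-p|\asymp h$ and (4) holds. The triangle $pxq$ shows that $u_p(x)$ makes an angle of at least $\theta$ with the pole. After space is scaled by $1/h$, the chart and its inverse therefore have bounded first and second derivatives near the wall. It follows that $s\asymp\delta$, and that $s$ changes by a factor $1+O(\delta)$ over a bounded visual distance.

By Lemma 5.7, chords of seam pieces that are close together inside $\Omega$ do not cross. Two parts of $W_{pq}$ may also be close across a thin gap outside $\Omega$. But every facet that meets $W_{pq}$ has $p$ and $q$ in its plane. In the chart, such a gap is a sector with straight sides, and no chord enters it. Hence the chords bound valid planar regions.

**Lemma 5.8.** *For small $\rho$, the visual angle of a panel corner is:*

- *the corresponding wedge angle, at a node on a segment;*
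- *$90^\circ$, at a node on a facet;*
- *at least $55^\circ$, at a junction.*

*Proof.* At a node on a segment, $u_p$ is parallel to the segment. Projection along $u_p$ then measures the wedge angle.

At a node on a facet, one side of the corner is tangent to the facet and the other is normal to it. Since $u_p$ is parallel to the facet, the two projected sides are perpendicular.

At a junction, let $p$ be any one of the four active sites, and let $l$ range over the other three. The tangent cone of the cell of $p$ is $\{v:u_p\cdot v\le u_l\cdot v\text{ for all }l\}$. Write $v=\xi-tu_p$ with $\xi\perp u_p$. The cone becomes
$$t\ge\max_l(-\zeta_l\cdot\xi),\qquad\text{where}\quad\zeta_l=\frac{u_l-(u_l\cdot u_p)u_p}{1-u_l\cdot u_p}.$$
The corner of $W_{pl}$ projects to the sector in which $l$ attains the maximum. Its visual angle is therefore the exterior angle at $\zeta_l$ of the triangle formed by the three points $\zeta_l$.

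These points are the stereographic projections of the $u_l$ from $u_p$, so
$$|\zeta_k-\zeta_l|=\frac{2\,|u_k-u_l|}{|u_p-u_k|\,|u_p-u_l|}.$$
Multiply all three sides by $\prod_l|u_p-u_l|$. In the notation of Lemma 5.5(c), and whichever site $p$ is, the sides are proportional to
$$|u_1-u_2|\,|u_y-u_3|,\qquad|u_2-u_3|\,|u_y-u_1|,\qquad|u_3-u_1|\,|u_y-u_2| .$$
The three distances $|u_y-u_i|$ are bounded below and agree up to $O(\rho)$. So, up to $O(\rho)$, the triangle is similar to $u_1u_2u_3$. Its exterior angles are at least $58^\circ-O(\rho)$. ∎

Thus every sharp corner comes from a sharp input wedge. Each wedge contains a dihedral angle of $T_0$, so $\phi\ge c$, and the index $m$ in Section 4.3 is at most $C$.

### 5.4 The Triangles

**Lemma 5.9.** *The triangles cut from a corner of angle $\phi$ have visual angles at most $110^\circ+o(1)$. Apart from the angle at $a_0$, all are at least $\min\{30^\circ,\phi+c\}-o(1)$.*

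*Proof.* By Lemma 5.7, we may compute in a flat sector, with $a_k$ and $b_k$ at distance $t_k$ from $a_0$. The first triangle has base angles $90^\circ-\phi/2$.

Let $\psi=\angle a_kb_{k+1}b_k$. The two triangles with index $k$ have angles
$$\big(\psi,\ \ 90^\circ+\tfrac\phi2,\ \ 90^\circ-\tfrac\phi2-\psi\big)\quad\text{and}\quad\big(\phi+\psi,\ \ 90^\circ-\tfrac\phi2,\ \ 90^\circ-\tfrac\phi2-\psi\big).$$
For $k<m$ we have $|a_kb_k|<1=|b_kb_{k+1}|$. Hence $\psi<45^\circ-\phi/4$. So the last angle of each triple exceeds $35^\circ$, and no angle exceeds $110^\circ$. Finally,
$$\tan\psi=\frac{\sin\phi}{t_{k+1}/t_k-\cos\phi}\ge\frac{\sin\phi}{5/3-\cos\phi}.$$
For $\phi\le30^\circ$, the right side is at least $1.08\tan\phi$. It increases on $[30^\circ,39^\circ]$, so $\psi>30^\circ$ there. ∎

**Lemma 5.10.** *The refinement of $P$ terminates. Its triangles have visual side lengths in $[1-o(1),\,2+o(1)]$ and visual angles in $[30^\circ-o(1),\,120^\circ+o(1)]$.*

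*Proof.* Two points *see* each other if the segment between them stays in $P$ and crosses no edge of $P$.

The edges of $P$ have visual lengths between $1-o(1)$ and $5/3+o(1)$. For a cutting chord $a_mb_m$, this follows from the minimality of $m$ and from $t_m/t_{m-1}\le5/3$.

Initial vertices that see each other are at least $1-o(1)$ apart. By Lemma 5.7, only opposite sides of a corner of angle $\phi<\pi$ need checking. In a flat sector,
$$|a_kb_l|^2=(t_k-t_l)^2+4t_kt_l\sin^2(\phi/2).$$
This is at least 1 for $k,l\ge m$ at a cut corner, and for all $k,l\ge1$ at an uncut one.

Consider a constrained Delaunay triangle with circumcenter $z$ and circumradius $R$. No vertex in its open circumdisk is visible from its interior. So the visible part of the disk is a convex region, cut from the disk by chords that lie on edges of $P$.

If $z$ is not hidden, it lies in this region, and every vertex it sees is at least $R$ away. Each insertion therefore preserves the separation $1-o(1)$. By packing, the process terminates.

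Suppose that $z$ is hidden. Then some edge $ab$ of $P$ contains a chord $a'b'$ that weakly separates $z$ from the triangle. Label it so that $a,a',b',b$ occur in this order. A vertex $v$ of the triangle off this chord has $\angle a'vb'\ge90^\circ$. All these points are within a bounded visual distance of one another, so we may scale to $s=1+o(1)$.

I claim that $|va|\ge1-o(1)$. This is clear if $v$ sees $a$. Otherwise, turn the segment $va'$ toward $va$. It meets a vertex visible from $v$ in the triangle $va'a$. The angle of that triangle at $a'$ is obtuse, so this vertex is no farther from $v$ than $a$ is. This proves the claim. Likewise, $|vb|\ge1-o(1)$.

Let $\gamma=\angle avb$, so that $\gamma\ge\angle a'vb'\ge90^\circ$. Then
$$\cos\gamma\ge1-\frac{|ab|^2}{2|va||vb|}\ge-\frac7{18}-o(1),$$
and hence
$$R=\frac{|a'b'|}{2\sin\angle a'vb'}\le\frac{|ab|}{2\sin\gamma}\le0.91+o(1).$$

At termination, then, every triangle has visual circumradius at most $1+o(1)$, whether or not its circumcenter is hidden. Its sides are at least $1-o(1)$. The sine rule gives the angle bounds. ∎

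All triangles now have visual sides $\asymp1$ and angles at least $c$. Each seam piece is $o(1)$-close to its chord in $C^1$. Restoring the seam pieces therefore gives a triangulation of each wall by curved triangles. These triangulations agree along the seams.

### 5.5 Dihedral Angles and Size Optimality

**Lemma 5.11.** *Let $pabd$ be an output tetrahedron, and let $\theta$ be the contact angle of its wall at $a$.*

*(a) Its dihedral angles along $pa$, $pb$, and $pd$ equal the visual angles of its triangle, up to $o(1)$.*

*(b) Its other three dihedral angles lie in $[\theta/2-o(1),\ \pi-\theta/2+o(1)]$.*

*(c) Its face angles are at most $\max\{156^\circ,\ \pi-\theta/2\}+o(1)$.*

*(d) Its diameter is $\asymp h(p)$, and its volume is at least $c\,\delta^2h(p)^3$.*

*Proof.* The base $abd$ has sides $\asymp\delta h$ and angles at least $c$. Its vertices lie on a small patch of a surface with curvature $O(1/h)$. So its plane is $o(1)$-close to the tangent plane of the wall. By (2),
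$$\frac{\operatorname{dist}(p,\text{plane }abd)}{|p-a|}=\sin(\theta/2)+o(1).\tag{5}$$
Together with $|p-a|\asymp h$, this proves (d).

The dihedral angle along $pa$ is the angle between the projections of $b-a$ and $d-a$ along $u_p(a)$. This proves (a). By Section 3.4, it does not matter which of the two sites is the apex.

The sine of the dihedral angle along $ab$ is
$$\frac{\operatorname{dist}(p,\text{plane }abd)}{\operatorname{dist}(p,\text{line }ab)},$$
which is at least the ratio in (5). The other base edges are treated in the same way. This proves (b).

Similarly, $\sin\angle pab$ is at least the ratio in (5), and the face angles at $p$ are $o(1)$. It remains to bound the angles of the base. The projection of the base along $u_p$ has singular values 1 and $\sin(\theta/2)+o(1)$. A planar linear map whose singular values have ratio $r\le1$ sends an angle $\beta$ to an angle of at least $2\arctan(r\tan(\beta/2))$.

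Apply this to the inverse projection and to the exterior angles of the base, which are visually at least $60^\circ-o(1)$. By (4), the true exterior angles are at least $2\arctan(\sin22^\circ\tan30^\circ)-o(1)$, which exceeds $24^\circ$. This proves (c). ∎

The appendix shows that the straight tetrahedra fit together to form a mesh of the PLC.

**Theorem 5.12.** *For every $A$ and every $0<\varepsilon<\pi/8$, there is a constant $K=K(A,\varepsilon)$ with the following property. If a PLC has an $A$-regular mesh $T_0$, then it has a mesh $T$ such that:*

1. *Every dihedral angle and every face angle is at most $7\pi/8+\varepsilon$.*
2. *Every dihedral angle is at least $\pi/8-\varepsilon$, except in certain tetrahedra. Each of these lies in a wedge of angle $\phi<\pi/8-\varepsilon$, has a vertex on the closed segment of that wedge, and has all dihedral angles at least $\phi$.*
3. *Every tetrahedron of $T$ has aspect ratio at most $K$. Its diameter is within a factor $K$ of that of each tetrahedron of $T_0$ that it meets.*
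4. *$|T|\le K\,|T_0|$.*

*Proof.* Run the algorithm with $\delta$ small. By Lemma A.1, its output $T$ is a mesh.

Statement 1 follows from (4) and Lemmas 5.9–5.11. These also give the lower bound $\pi/8-\varepsilon$ at every base edge, and at every edge of a tetrahedron whose base comes from the refinement.

Now consider a triangle cut from a corner of angle $\phi$. By Lemma 5.8, the corner lies on a segment, and $\phi$ is the angle of a wedge. Both sites of the wall lie on the closed segment, so both tetrahedra lie in that wedge. In $pa_0a_1b_1$, the two faces along $pa_0$ lie in the two sides of the wedge. That dihedral angle is exactly $\phi$. All other dihedral angles at edges through $p$, in any tetrahedron from this corner, are at least $\min\{30^\circ,\phi+c\}-o(1)$. For small $\delta$, this is at least $\min\{\pi/8,\phi\}$. This proves statement 2.

All estimates were uniform, so $\delta$ can be fixed in terms of $A$ and $\varepsilon$. Lemma 5.11(d) then bounds the aspect ratio.

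An output tetrahedron with an old apex $p$ lies in $\Omega\cap B(p,w_p)$. It is convex, so by Lemma 5.1(b) it stays within the tetrahedra of $T_0$ that contain $p$. One with a new apex lies in a single tetrahedron of $T_0$. The regularity of $T_0$ now gives the rest of statement 3.

Finally, the tetrahedra of $T$ that meet $\tau\in T_0$ have disjoint interiors. Each has volume at least $c\,\delta^2(\operatorname{diam}\tau)^3$, and all lie in a ball of radius $C\operatorname{diam}\tau$. So there are at most $C\delta^{-2}$ of them, which proves statement 4. ∎

**Corollary 5.13.** *Let $\phi$ be the smallest wedge angle of a PLC.*

1. *If $\phi\ge22^\circ$, the PLC has a size-optimal mesh with all dihedral angles in $[22^\circ,158^\circ]$.*
2. *If $\phi<\pi/8$, the largest possible minimum dihedral angle of a mesh of the PLC is exactly $\phi$, and a size-optimal mesh attains it.*

*Proof.* Every mesh is $A$-regular for some $A$. For the first statement, take $\varepsilon=0.5^\circ$. For the second, take $\varepsilon<\pi/8-\phi$. No mesh does better, because every mesh has a tetrahedron in the sharpest wedge with an edge on its segment. ∎

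## 6 Discussion

Most of the construction supports the planar bound $\pi/6$. The old sites have contact angles of nearly $\pi/3$ or more, and away from sharp wedges the walls are meshed with angles of nearly $\pi/6$ or more. The only loss occurs in Lemma 5.4. Four directions that are $60^\circ$ apart can form a square inside a cap of radius $45^\circ$, so that lemma cannot be improved. I do not know whether a different construction reaches $\pi/6$, and I do not claim that $\pi/8$ is the best constant.

The result is theoretical. The constant $K$ comes partly from compactness and is presumably very large. The meshes need not be Delaunay, and I have neither implemented the algorithm nor analyzed its running time. The main remaining problem is to combine a substantial dihedral angle bound with a small explicit bound on the aspect ratio, for inputs that permit one.

The reflection property of Section 3.4 holds in every dimension, which suggests meshing the walls recursively. Above three dimensions, four cells meet along sets of positive dimension, so Step 2 would need a replacement.

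## Appendix A. Straightening the Mesh

**Lemma A.1.** *For small $\delta$, the output tetrahedra form a mesh of the PLC.*

*Proof.* Cone the curved triangulation of each wall to its two sites. By Lemma 5.6, this decomposes $\Omega$ into curved simplices, and each relatively open simplex lies in one feature.

Define a continuous map $g:\Omega\to\mathbb R^3$ as follows. Fix all vertices. Map each edge on a wall homeomorphically onto its chord, and extend this to a homeomorphism from each curved triangle onto its straight triangle. Then set
$$g\big(p+t(x-p)\big)=p+t\big(g(x)-p\big)$$
for $x$ on a wall of $p$ and $0\le t\le1$. The map $g$ takes each curved simplex homeomorphically onto the corresponding straight one. It takes the closure of each feature $S$ into the affine hull of $S$.

On each simplex of full dimension in $S$, the map preserves orientation:

- On a segment, it is the identity.
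- On a facet, it replaces a sector over a short arc, transversal to the rays from $p$, by the triangle over the chord.
- In a chamber, the curved and straight bases have the same orientation as seen from $p$. This follows from the bounds on the charts and the lower bound on the angles of the triangles.

I show by induction on dimension that $g$ maps each feature $S$ bijectively onto itself. This is clear for vertices and segments. For a facet or chamber, work in the affine hull of $S$. Call a point *generic* if it avoids the affine hulls of all features and straight simplices of dimension less than $\dim S$.

The straight-line homotopy from the identity to $g$ keeps each point of $\partial S$ in the affine hull of its own feature. So the degree of $g$ on $S$ at a generic point $z$ is 1 if $z\in S$, and 0 otherwise. Since $g$ preserves orientation, this degree is the number of preimages of $z$ in $\overline S$.

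Next, $g$ is open on $S$. Indeed, $g$ is finite-to-one, so each $x\in S$ has arbitrarily small neighborhoods $U$ with $g(x)\notin g(\partial U)$. The degree of $g$ on $U$ is constant near $g(x)$. It is positive, because generic points arbitrarily near $g(x)$ have preimages in $U$. Thus $g(U)$ contains a neighborhood of $g(x)$.

Suppose that $g(x)=g(x')$ for distinct points $x\in S$ and $x'\in\overline S$. The image of a small neighborhood of $x$ would then overlap, in an open set, the image of a part of a full-dimensional simplex near $x'$. Some generic point would have two preimages, which is impossible. Hence $g$ is injective on $S$, and $g(S)$ misses $g(\partial S)$. By induction, $g(\partial S)=\partial S$.

The count of generic preimages also shows that $g(\overline S)=\overline S$. Therefore $g(S)=S$.

So $g$ is a homeomorphism of $\Omega$ that preserves every feature. The straight open simplices are disjoint, they cover $\Omega$, and each lies in one feature. ∎
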